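# Common fixed points of nilpotent groups of surface homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every locally nilpotent group of homeomorphisms isotopic to the identity of a compact surface of negative Euler characteristic has a common contractible fixed point. This removes the $C^1$ hypothesis from theorems of Franks–Handel–Parwani and Ribón. We also prove that a finitely generated nilpotent group of orientation-preserving homeomorphisms of the plane with a bounded orbit has a common fixed point.

## 1. Introduction

Let $S$ be a compact connected surface with $\chi(S)<0$. Each $f\in\mathrm{Homeo}_0(S)$ has a unique lift to $\tilde S$ commuting with all deck transformations. For $G\le \mathrm{Homeo}_0(S)$, let $\mathrm{Fix}_c(G)$ be the projection of the common fixed set of these lifts.

**Previous results.** Franks, Handel and Parwani [FHP2] proved that $\mathrm{Fix}_c(G)\neq\emptyset$ when $S$ is closed and oriented and $G$ is an abelian group of $C^1$ diffeomorphisms. The strongest extension I know is due to Ribón [R2]. It covers locally nilpotent groups of $C^1$ diffeomorphisms of any compact $S$ with $\chi(S)<0$.

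Both results rest on a planar theorem: a nilpotent group of orientation-preserving $C^1$ diffeomorphisms of $\mathbb R^2$ with a bounded orbit has a fixed point. This was proved in [FHP1] for finitely generated abelian groups, in [R1] for finitely generated nilpotent groups, and in general by Firmo, Le Calvez and Ribón (see [R2, §3]).

For homeomorphisms, the results I know need extra hypotheses. Examples are an action of a connected Lie group [P], finiteness of fixed point sets [H2], and generators Lipschitz-close to the identity [FRV].

**New results.** We remove the differentiability hypothesis.

**Theorem A.** *Let $S$ be a compact connected surface with $\chi(S)<0$, and let $G\le\mathrm{Homeo}_0(S)$ be locally nilpotent. Then $\mathrm{Fix}_c(G)\neq\emptyset$.*

**Theorem B.** *A finitely generated nilpotent group of orientation-preserving homeomorphisms of $\mathbb R^2$ that preserves a nonempty compact set has a common fixed point.*

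**Corollary C.** *A locally nilpotent group of orientation-preserving homeomorphisms of $\mathbb R^2$ has a common fixed point in every invariant nonseparating continuum. In particular, any commuting family of orientation-preserving homeomorphisms of the closed disc has a common fixed point.*

To my knowledge, all three statements are new even for two commuting homeomorphisms. In Theorem A, nilpotent cannot be weakened to metabelian: the orientation-preserving affine group of the line acts without fixed points on every compact surface [P].

**Method.** The $C^1$ proofs use the fact that a diffeomorphism is isotopically trivial, relative to its fixed set, near the accumulation points of that set. This fails for homeomorphisms. Our replacement is Proposition 4.1, a reduction theorem relative to finite unions of minimal sets. Lemma 3.5 then passes from finitely many minimal sets to all of them.

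Three ideas come from [FHP1, FHP2, R1, R2]: lifting to covers of complements of invariant sets, using Thurston models to choose the lifts, and applying the pigeonhole principle to many subgroups. The pseudometrics of §4 are a form of Handel's global shadowing [H1]. Lemma 3.3 is a noncompact version of an inequality of Jiang, Wang and Zhang [JWZ].

## 2. Conventions and standard tools

Until §8, surfaces are oriented. Actions preserve orientation and need not be faithful. Minimal sets are compact. We write $P=S^2\setminus\{\infty\}$ for the plane, and $Y^\infty=Y\cup\{\infty\}$.

In a finitely generated nilpotent group $G$, every subgroup is finitely generated and subnormal. If $G$ is nonabelian, every subgroup $\langle f,[G,G]\rangle$ has smaller nilpotency class. If $G/[G,G]$ has rank at most one, $G$ is virtually cyclic.

**Nielsen classes.** Let $E$ be a closed $f$-invariant set. A *lift rel $E$* is a lift $\hat f$ of $f$ to the universal cover of an invariant component $U$ of the complement of $E$. Let $Z(\hat f)$ be the group of deck transformations commuting with $\hat f$.

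If nonempty, $\mathrm{Fix}(\hat f)/Z(\hat f)$ is a *Nielsen class rel $E$*. It is open and closed in $\mathrm{Fix}(f)\setminus E$. For $x$ in the class, $Z(\hat f)$ is the subgroup of $\pi_1(U,x)$ fixed by $f$. The same definitions and facts apply to the common fixed points of a finitely generated group.

When the class is compact, $\mathrm{ind}(\hat f)$ denotes its fixed point index [D]. We call $\hat f$ a **node** if $\mathrm{Fix}(\hat f)$ is compact and nonempty. In that case $Z(\hat f)=1$.

We use the following standard results. General references are [FM, I].

**(F1)** A finite family of loops, or of finitely generated subgroups of $\pi_1$, fills a compact $\pi_1$-injective subsurface, unique up to isotopy. For subgroups, finitely many of their elements already fill it. A homeomorphism permuting a finite family of free homotopy classes preserves the filled subsurface up to compactly supported isotopy, and has a power isotopic to the identity on it.

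**(F2)** On a surface of finite type with $\chi<0$, the following hold.

- Solvable groups of mapping classes are virtually abelian [BLM]. Such a group has an invariant multicurve and a finite-index subgroup acting on each complementary piece either trivially or through a cyclic pseudo-Anosov group.
- The canonical reducing curves of a mapping class cross none of its periodic curves. A loop that cannot be homotoped off a pseudo-Anosov piece has infinite orbit.
- An abelian group with no invariant essential multicurve is realized by a group of periodic and pseudo-Anosov homeomorphisms. A lift of a nontrivial such homeomorphism has at most one fixed point, and that point has nonzero index.
- A class commuting with a pseudo-Anosov map has a representative multiplying the two transverse measures by $t$ and $t^{-1}$, for some $t>0$.
- The pure mapping class group of a punctured sphere is torsion free. Each of its elements is a multitwist or has a pseudo-Anosov piece.

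**(F3)** [I, Lemma 4.2] For a multitwist $\tau=\prod T_{c_j}^{n_j}$ and simple closed curves $a,b$,
$$i(\tau a,b)+i(a,b)\ \ge\ \sum_j(|n_j|-2)\,i(a,c_j)\,i(c_j,b).$$

**(F4)** [K] Let $a$ be a nontrivial loop based at $x$, filling a subsurface $R_a\ni x$. The point-push along $a$ is supported in $R_a$. If $R_a$ is an annulus, it is a product of opposite nonzero twists about the two boundary curves. Otherwise it is pseudo-Anosov on $R_a\setminus\{x\}$.

**(F5)** [BK] An orientation-preserving homeomorphism of a connected oriented manifold preserves every component of the complement of its fixed set.

We also need three elementary remarks.

**(E1)** Let $W\subset S^2$ be a compact connected subsurface. Let $Y$ be a closed set disjoint from $W$ that meets every complementary disc. Then $S^2\setminus Y$ retracts onto $W$. So paths or loops in $W$ that are homotopic in $S^2\setminus Y$ are homotopic in $W$.

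**(E2)** Let a finitely generated group $N$ fix a finite set $Y$ pointwise and preserve a closed set $E$ disjoint from $Y$. Suppose $h$ is supported in sufficiently small discs about the points of $Y$, and $h(Y)\subset\mathrm{Fix}(N)$. Then $h^{-1}gh$ is isotopic to $g$ rel $Y\cup E$ for every $g\in N$. For generators this is the Alexander trick, and the general case follows by taking products.

**(E3)** Let $K\subset P$ be nonempty, compact and $f$-invariant. Take closed discs with $K\subset\operatorname{int}D$ and $D\subset\operatorname{int}D'\cap\operatorname{int}f(D')$. At a fixed point $x\notin\operatorname{int}D'$, a loop in $P\setminus\operatorname{int}D'$ winding once around $D$ is homotopic to its image in $P\setminus D$. So it is a nontrivial fixed element of $\pi_1(P\setminus K,x)$. For a finitely generated group, one disc $D'$ and one loop serve for all generators.

## 3. An index inequality

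Fix a closed surface $S$ with a metric built from unit equilateral triangles. A *domain* is one of the following:

- $S$ itself, with the function $\delta\equiv\operatorname{diam}S$;
- a connected surface $M$ with a local homeomorphism to $S$ and the pulled-back length metric, such that the function
$$\delta(z)=\inf\{\text{lengths of paths }[0,1)\to M\text{ starting at }z\text{ with no limit in }M\}$$
is bounded.

Covers of noncompact domains are domains. If $E\subset M$ is closed and nonempty, each component of $M\setminus E$ is a domain, with function $\min(\delta,d(\cdot,E))$.

A *$C$-path from $z$ to $w$* in $\tilde M$ is a path of length at most $C\delta(z)$ along which $\delta\ge\delta(w)/C$. A lift $\hat f$ of a homeomorphism of $M$ is **tame** if, for every $C$, the set of points $z$ joined to $\hat fz$ by a $C$-path is relatively compact modulo $Z(\hat f)$. The Nielsen class of a tame lift is compact.

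**Lemma 3.1.**

(a) *If for each $C$ the set above projects into a compact subset of $M$, then $\hat f$ is tame.*

(b) *Let $\tilde f$ be tame and commute with $\pi_1M$. Let $E$ be a nonempty compact invariant set over which $\tilde f$ has no fixed point. Then every lift rel $E$ covering $\tilde f$ is tame.*

*Proof.* (a) Take a sequence $z_n$ in the set. The projected paths have bounded length and $\delta$ is bounded below on them, so a subsequence converges uniformly. Hence there are deck transformations $T_n$ such that $T_nz_n$ and $T_n\hat fz_n$ converge. The lifts $T_n\hat fT_n^{-1}$ are then eventually equal, so $z_n$ converges modulo $Z(\hat f)$.

(b) The displacement of $\tilde f$ is bounded below over a neighbourhood of $E$. So if $z$ is joined to $\hat fz$ by a $C$-path, both points project outside a neighbourhood of $E$ that depends only on $C$. There the two functions $\delta$ are comparable, so the path projects to a $C'$-path in $\tilde M$. Now use the tameness of $\tilde f$ and apply (a). ∎

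**Lemma 3.2.** *A noncompact domain $M$ has a strong deformation retraction $r_t$ onto a locally finite graph with the following properties. The final map $r$ satisfies $r\circ r_t=r$. In $\tilde M$ there is a $C$-path from $r_t(w)$ to $w$ for all $t$ and $w$. The constant $C$ depends only on $S$ and an upper bound for $\delta$.*

*Proof.* Subdivide the triangles of $S$ repeatedly at midpoints. Call a lift to $M$ of a triangle of side $2^{-n}$ *small* if $\delta\ge10\cdot2^{-n}$ on it. The maximal small triangles tile $M$ in a locally finite way, and the side $|\sigma|$ of a tile is comparable to $\delta$ on $\sigma$. Regard the tiles as the polygons of a cell decomposition.

Let $h(\sigma)$ be the infimum of $\sum|\sigma_k|$ over infinite sequences of edge-adjacent tiles starting at $\sigma$. From any $z$, some path of length $\delta(z)/2$ reaches a point where $\delta\le\frac23\delta(z)$, and it meets boundedly many tiles. Iterating shows that $h(\sigma)$ is comparable to $|\sigma|$.

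Choose a neighbour $s\sigma$ with $h(\sigma)=|\sigma|+h(s\sigma)$, and an edge $e_\sigma$ common to $\sigma$ and $s\sigma$. Each tile has finitely many iterated $s$-preimages, because their sides are bounded below and $h$ is bounded.

During the time interval $[h(s\sigma),h(\sigma)]$, collapse $\sigma$ onto $\partial\sigma\setminus\operatorname{int}e_\sigma$. At that time $e_\sigma$ is a free edge. The points of a given tile undergo only finitely many collapses. So this defines a deformation retraction onto a subgraph of the $1$-skeleton, with $r\circ r_t=r$.

If $r_t(w)\in\sigma$, the reversed track of $w$ runs through a chain $\sigma,s\sigma,\dots,s^k\sigma$, for a suitable choice of the tile $\sigma$. This chain has total size at most $h(\sigma)$, and $h$ decreases along it. Straightening the track in each tile gives the $C$-path. ∎

**Lemma 3.3.** *If $M$ is a noncompact domain and $\hat f$ is tame, then $H=Z(\hat f)$ is finitely generated and $\mathrm{ind}(\hat f)\le1-\operatorname{rank}H$.*

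*Proof.* Let $\mathcal T\subset\tilde M$ be the tree covering the graph of Lemma 3.2. By tameness, the fixed points of the maps $r_t\hat f$ form a compact set modulo $H$. By homotopy invariance and commutativity of the index, $\mathrm{ind}(\hat f)$ is the index of $\mathrm{Fix}(\varphi)/H$, where $\varphi=r\hat f|_{\mathcal T}$.

Let $\Theta\subset\mathcal T/H$ be a compact connected subgraph that contains this set in its interior and whose frontier points lie in the interiors of edges. Let $\mathcal T_0$ be a component of its preimage, and let $q:\mathcal T\to\mathcal T_0$ be the nearest-point retraction.

The map $q\varphi|_{\mathcal T_0}$ commutes with $\pi_1\Theta$, so its class has index $\chi(\Theta)$. Its additional fixed points are the frontier points $p$ for which $\varphi(p)$ lies beyond $p$. The map is constant near each of these, so each has index $1$. Therefore
$$\mathrm{ind}(\hat f)+\#\{\text{such frontier points of }\Theta\}=\chi(\Theta).\tag{3.1}$$
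Since $\Theta$ can be taken arbitrarily large, the lemma follows. ∎

The next lemma is a variant of [FHP1, Proposition 5.3] and of a result of Firmo, Le Calvez and Ribón quoted in [R2, §3].

**Lemma 3.4.** *Let $f$ be a homeomorphism of $P$, and let $K$ be a nonempty compact invariant set containing no fixed point. Then $f$ has a node rel $K$ of index $1$.*

*Proof.* Take $D'$ as in (E3). Let $f_1$ be a homeomorphism equal to $f$ on $D'$ and to a half-turn outside a larger round disc $D''$. The finitely many classes of $f_1$ rel $K\cup\partial D''$ that lie in $D''$ have total index $1$. Their lifts are tame by Lemma 3.1(b). By Lemma 3.3, one of them has index $1$ and trivial $Z$.

The lift of $f$ that agrees with it over $D'$ also has trivial $Z$. By (E3), all fixed points of both lifts lie over $\operatorname{int}D'$. So the two lifts have the same fixed set and the same index. ∎

**Lemma 3.5.** *Let $f$ be a homeomorphism of $P$ with compact fixed set $A$, and let $L$ be a closed invariant set disjoint from $A$. Let $\mathcal K$ be a nonempty family of nonempty compact invariant subsets of $L$, closed under finite unions, whose union is dense in $L$. Suppose $A$ is a single Nielsen class rel every $K\in\mathcal K$. Then $A$ is the class of a node rel $L$.*

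*Proof.* By Lemma 3.4, $A$ is the class of a node $\hat f_K$ of index $1$ rel each $K$. Fix $K_0\in\mathcal K$. There is $\eta>0$ such that, for $K=K_0$,
$$d(z,\hat f_Kz)\ge\eta\quad\text{whenever }z\text{ projects within }\eta\text{ of }L^\infty.\tag{3.2}$$
Otherwise, points with displacement tending to $0$ would have projections converging to a fixed point in $L^\infty$, which must be $\infty$. Then $\hat f_{K_0}$ would commute with a loop around $\infty$, contradicting $Z(\hat f_{K_0})=1$.

For $K\supset K_0$, the cover rel $K$ maps to the cover rel $K_0$ equivariantly and without increasing distances. So (3.2) holds for all these $K$ with the same $\eta$. By Lemma 3.1(a), $\hat f_K$ and $\hat f_K^{-1}$ are tame.

Let $C\ge1$ be the constant of Lemma 3.2 for subdomains of $S^2$, and choose $\varepsilon<\eta/(4C+2)$. Put $W=\{z:d(z,L^\infty)\ge\varepsilon\}$. Choose a compact subsurface $W'\subset P\setminus L$ containing $W\cup f(W)$ whose complementary components all meet $L^\infty$. Choose $K\supset K_0$ so that $K^\infty$ meets these components and is $\varepsilon$-dense in $L^\infty$. Write $\hat f=\hat f_K$.

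Join two fixed points $x_1,x_2$ of $\hat f$ by their tracks under $r_t$ and the segment $[rx_1,rx_2]$ of the tree. We claim that $\delta\ge2\varepsilon$ along this path. On the tracks, this follows from (3.2) and Lemma 3.2.

Suppose $\delta(p)<2\varepsilon$ at a point $p$ of the segment, which we may take interior to an edge. The connected set $\ell=r^{-1}(p)$ lies within $2C\varepsilon$ of $p$, so $\hat f\ell\cap\ell=\emptyset$ by (3.2). Its complement has two components $V_1\ni x_1$ and $V_2\ni x_2$, the preimages of the two half-trees.

Say $\hat f\ell\subset V_2$. The connected set $V_1\cup\ell$ misses $\hat f\ell$ and contains $x_1$, so it lies in $\hat fV_1$. Thus $\hat f^{-1}\ell\subset V_1$.

No map $r_t\hat f^{\pm1}$ has a fixed point on $\ell$. So we can apply the count (3.1) in each half-tree, with $p$ as a frontier point. It gives
$$\mathrm{ind}(\hat f,V_1)\le0,\qquad \mathrm{ind}(\hat f^{-1},V_2)\le0.$$
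An orientation-preserving surface homeomorphism and its inverse have the same indices. Hence $\mathrm{ind}(\hat f)\le0$, a contradiction. This proves the claim.

The path therefore projects to a path $\alpha$ in $W$. It is homotopic to $f\alpha$ in $P\setminus K$, hence in $W'$ by (E1). So $A$ is a single class rel $L$.

Finally, by (E1), a nontrivial fixed element of $\pi_1(P\setminus L,x)$ with $x\in A$ would remain nontrivial in $\pi_1(P\setminus K,x)$ for large $K$. So there is none, and the class comes from a node. ∎

## 4. Reduction relative to finitely many minimal sets

In §§4–5 we assume:

> **(H)** $G=N\rtimes\langle f\rangle$ is a finitely generated nilpotent group, with $\langle f\rangle\cong\mathbb Z$, acting on $P$. The set $K\subset\mathrm{Fix}(N)$ is a nonempty finite union of minimal sets and contains no fixed point of $f$.

In this section $K$ is also totally disconnected. A simple closed curve in $P\setminus K$ is *essential* if it encloses at least two points of $K$, but not all of them. A *disc system* is a finite, possibly empty, family of disjoint closed discs with essential boundaries whose isotopy classes are permuted by $G$.

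Given a disc system, let $\bar K\subset K$ consist of the points outside the discs together with one marked point in each disc. For $\gamma\in G$, choose a homeomorphism $k$ supported in the discs with $k\gamma\bar K=\bar K$. Let $\bar\gamma$ be the class of $k\gamma$, where two homeomorphisms are identified if they induce the same map of $\bar K$ and the same outer automorphism of $\pi_1(P\setminus\bar K)$.

This defines a homomorphism from $G$ onto a group $\bar G$. Let $\bar N$ be the image of $N$. The set $\bar K$ is a finite union of $\bar f$-minimal sets. Changing the marked points only conjugates these data.

For $g\in N$ and a finite set $Y\subset K$, let $g_Y$ be the pure mapping class of $g$ on $(S^2,Y^\infty)$. By (E1), $\bar g=1$ if and only if $g_Y=1$ for all finite $Y\subset\bar K$.

**Proposition 4.1.** *There is a disc system such that:*

1. *no essential curve of $(P,\bar K)$ has a $\bar G$-orbit consisting of pairwise disjoint curves;*
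2. *$\bar G$ is abelian;*
3. *$\bar K$ is finite or $\bar N$ is trivial.*

To prove it, choose a disc system that minimizes first the number of infinite minimal sets in $\bar K$, and then the number of isolated points of $\bar K$.

### Proof of (1)

Suppose there is such an orbit. Take an invariant probability measure of full support on $\bar K$. The curves of the orbit enclose clopen sets of equal positive measure. Disjoint curves enclosing the same set are isotopic, so distinct curves of the orbit are not nested. Hence they bound finitely many disjoint discs.

These discs, together with the old discs outside them, form a disc system. The new discs either cover an infinite minimal set of $\bar K$ or reduce the number of its isolated points. This contradicts our choice.

### Proof of (2)

Call a tuple *almost periodic* if it lies in a minimal set of the diagonal action. Such tuples are dense in $K^n$ and in $\bar K^n$. Indeed, take an almost periodic point $(y_1,\dots,y_s)$ in the product of the minimal sets. Then every tuple of iterates of the $y_j$ is almost periodic.

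If $\bar G$ is not abelian, then $\bar N$ is not central. By nilpotency there are $a\in\bar N$ and $b\in\bar N\cup\{\bar f\}$ such that $z=[b,a]\in\bar N$ is central and nontrivial. By (E2) we may choose an almost periodic $Y\subset\bar K$ with $z_Y\ne1$.

If $b\in\bar N$, put $\beta=b_Y$ and $m=1$. If $b=\bar f$, choose $m>0$ with $\bar f^mY$ very close to $Y$. Let $h$ be a small homeomorphism taking $Y$ to $\bar f^mY$, and let $\beta$ be the pure class of $h^{-1}\bar f^m$ on $(S^2,Y^\infty)$.

In both cases, using (E2) in the second, $[\beta,a_Y]=z_Y^m$ and $z_Y$ commutes with $\beta$ and $a_Y$. Since $z_Y$ has infinite order, these elements generate a nilpotent group that is not virtually abelian. This contradicts (F2).

### Proof of (3): the multitwist case

Suppose that $\bar K$ is infinite and that $\bar g\neq1$ for some $g\in N$. We will contradict (1).

First assume that $g_Y$ is a multitwist for every finite $Y\subset\bar K$. Choose $X$ with $g_X\ne1$, and a twist curve $c$ of $g_X$.

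Cover $\bar K^\infty$ by the interiors of finitely many disjoint closed discs $D_i'$, each containing at most one point of $X^\infty$. Take a finer cover of the same kind by discs $D_l$, each meeting $\bar K^\infty$, such that $D_l\cup g^3D_l$ lies in the interior of some $D_i'$. Let $W=S^2\setminus\bigcup\operatorname{int}D_l$. Choose a finite $Y_1\supset X$ in $\bar K$ such that $Y_1^\infty$ meets every $D_l$.

Let $Y\supset Y_1$, and let $c'$ be a twist curve of $g_Y$ that becomes $c$ when $Y\setminus X$ is forgotten. Then $c'$ cannot be isotoped into any $D_i'$. If $D_l\cup g^3D_l\subset D_i'$, then (F3) applied to $g_Y^3$ gives
$$i(\partial D_l,c')\,i(c',\partial D_i')=0.$$
Whichever factor vanishes, $c'$ can be isotoped off $D_l$. So $c'$ can be isotoped into $W$.

Forgetting points sends a multitwist to the product of the twists about the image curves. So $g_{Y_1}$ has a twist curve $b\subset W$ lying over $c$. Likewise, for every $Y\supset Y_1$ some twist curve of $g_Y$ lies over $b$. That curve lies in $W$, so it equals $b$ by (E1).

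Thus $b$ is a twist curve of $g_Y$ for all large $Y$. Since $\bar g$ is central, the same holds for every $\bar G$-translate of $b$. Any two translates are therefore disjoint rel all large $Y$, hence rel $\bar K$. This contradicts (1).

### Proof of (3): the pseudo-Anosov case

Otherwise some $g_Y$ has a pseudo-Anosov piece. Keeping one point for each inner end of that piece gives a set $X$ for which $g_X$ is pseudo-Anosov. By (E2), after changing the marked points, we may assume that $X\subset\bar K$ is almost periodic under $f$ as a tuple in $K$. Let $\phi$ be a pseudo-Anosov representative of $g_X$, with dilatation $\lambda$.

**Step 1: uniform models.** The closure of $\{f^nX:n\ge0\}$ is a compact set of tuples with distinct entries. By (2), $f^n$ conjugates $g_X$ to $g_{f^nX}$. Cover this closure by finitely many neighbourhoods in which (E2) applies. We obtain a relatively compact family of homeomorphisms $h_n$ of $S^2$, with $h_0=\mathrm{id}$, such that:

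- $h_nf^n$ fixes $X^\infty$ pointwise;
- $g_n=h_ngh_n^{-1}$ is isotopic to $\phi$ rel $X^\infty$.

The class of $h_nf^n$ commutes with $g_X$, so it has a scaling factor $t$ as in (F2). Choose $\gamma_n=f^ng^{j_n}$ so that $t_n=t(h_n\gamma_n)\in[1,\lambda)$. The maps $h_{n+1}fh_n^{-1}$ represent finitely many mapping classes, so the differences $j_{n+1}-j_n$ are bounded.

**Step 2: invariant pseudometrics.** Let $\mathcal H$ be the completion of the universal cover of $S^2\setminus X^\infty$ in the flat metric of $\phi$. Call the added points *cusps*. The transverse measures give deck-invariant pseudometrics $d^\pm$ on $\mathcal H$, which lifts of $\phi$ multiply by $\lambda^{\pm1}$. Their sum $d$ is comparable to the flat metric. There is $\varepsilon_1>0$ such that:

- **(P1)** Distinct cusps are at distance at least $\varepsilon_1$.
- **(P2)** A deck transformation $T$ fixing no cusp satisfies $\lim_k d(z,T^kz)/k\ge\varepsilon_1$.
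- **(P3)** If $T\neq1$ fixes a cusp $p$, then $d^\pm(z,Tz)=2d^\pm(z,p)$.

The first two hold because saddle connections and closed flat geodesics have lengths bounded below. The third holds because the singular leaf through $p$ cuts $\mathcal H$ into sectors, none of which is preserved by $T$.

By relative compactness, corresponding lifts of $g_n^{\pm1}$ and $\phi^{\pm1}$ are a bounded distance apart, uniformly in $n$. Summing a geometric series gives deck-invariant pseudometrics $w_n^\pm$ and a constant $C$ such that
$$\bigl|w_n^\pm(a,b)-\lambda^{-j}d^\pm(\tilde g_n^{\pm j}a,\tilde g_n^{\pm j}b)\bigr|\le C\lambda^{-j}\qquad(j,n\ge0).\tag{4.1}$$
Lifts of $g_n$ multiply $w_n^\pm$ by $\lambda^{\pm1}$. Put $w_n=w_n^++w_n^-$ and $w=w_0$.

By (4.1), properties (P1)–(P3) also hold for $w$ and $w_0^\pm$. For (P1), note that $\tilde g$ and $\tilde\phi$ agree on cusps. Equicontinuity of the $g_n^{\pm j}$ for fixed $j$, together with (4.1), gives:

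- **(P4)** For each $\varepsilon>0$ there is $\eta>0$ with the following property. If a path of diameter less than $\eta$ has interior disjoint from $X^\infty$, then the endpoints of its lift are within $w_n$-distance $\varepsilon$, for every $n$.

We claim that for a lift $\tilde F$ of $h_n\gamma_n$,
$$w_0^\pm(a,b)=t_n^{\mp1}\,w_n^\pm(\tilde Fa,\tilde Fb).\tag{4.2}$$
Consider the complete metric space of deck-invariant functions on $\mathcal H^2$ at finite uniform distance from $d^\pm$. By (2), each $e\in N$ has a scaling factor $t(e)$. It acts on this space by the similarity
$$v\mapsto t(e)^{\mp1}v(\tilde e\,\cdot,\tilde e\,\cdot).$$
An element with $t(e)\neq1$ has exactly one fixed point, and for $g$ this point is $w_0^\pm$. Since $\langle g\rangle$ is subnormal in $N$, all of $N$ fixes $w_0^\pm$. The right side of (4.2) is fixed by $\gamma_n^{-1}g\gamma_n\in N$, whose scaling factor is $\lambda$. This proves (4.2).

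**Step 3: a gap.** Let $\mathbf K\subset\mathcal H$ be the preimage of $K^\infty$, including the cusps. Put $\varepsilon_0=\varepsilon_1/((\lambda+1)(\lambda+2))$. We show that
$$a,b\in\mathbf K,\quad w(a,b)<\varepsilon_0\quad\Longrightarrow\quad w(a,b)=0.\tag{4.3}$$

Two points fixed by the same lift of $g$ are at $w$-distance $0$. Choose lifts $\tilde g_a$ and $\tilde g_b$ fixing $a$ and $b$, and put $T=\tilde g_a^{-1}\tilde g_b$. If $T=1$ we are done.

Otherwise, $w(Tb,b)\le(\lambda+1)w(a,b)<\varepsilon_1$, so $T$ fixes a cusp $p$ by (P2). By (P3), both $w(a,p)$ and $w(b,p)$ are less than $(\lambda+2)\varepsilon_0$. Then
$$w(\tilde g_ap,p)\le(\lambda+1)w(a,p)<\varepsilon_1.$$
So $\tilde g_ap=p$ by (P1), and $w(a,p)=0$. Likewise $w(b,p)=0$. This proves (4.3).

**Step 4: a curve whose images stay in a compact set.** The function $u(z)=w(\tilde z,\mathbf K)$ on $S^2$ is continuous by (P4) and vanishes on $K^\infty$.

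Consider a loop in $\{u<\varepsilon_0/3\}\setminus X^\infty$, with deck transformation $T$. Subdivide a lift of it finely, and choose a nearby point of $\mathbf K$ at each vertex, with the last choice equal to $T$ applied to the first. By (4.3), $w(a,Ta)=0$ for some $a$. So by (P2), the loop is trivial or peripheral in $S^2\setminus X^\infty$.

Choose a compact subsurface $Q$ with
$$\{u\le\varepsilon_0/6\}\subset\operatorname{int}Q\subset Q\subset\{u<\varepsilon_0/3\}.$$
Each curve of $\partial Q$ bounds a disc containing at most one point of $X^\infty$. Since $|X^\infty|\ge4$, these discs are nested or disjoint. The complement of their union is connected and contains a simple closed curve $c$ that is essential rel $X$. This complement misses $\partial Q$ and cannot lie in $Q$. Hence $u>\varepsilon_0/6$ on $c$.

Suppose that $z\in c$ and that $\gamma_nz$ is very close to $K^\infty$. Join $\gamma_nz$ to $K^\infty$ by a shortest path. Equicontinuity of the $h_n$, (P4) and (4.2) then show that $u(z)$ is very small, uniformly in $n$. This is impossible. So the curves $\gamma_nc$ stay a definite distance from $K^\infty$.

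The corrections $k$ used to define $\bar\gamma_n$ can be chosen from a relatively compact family. Therefore **all the curves $\bar f^n\bar g^{j_n}c$, for $n\ge0$, lie in one compact subsurface of $P\setminus\bar K$.**

**Step 5: an invariant curve.** The shift-orbit closure of the bounded sequence $(j_{n+1}-j_n)$ contains a recurrent sequence. Let $\Lambda\subset\mathbb Z^2$ be the graph of its partial sums. Every finite subset of $\Lambda$ has a translate inside $\{(n,j_n):n\ge0\}$.

Strictly increasing chains of filled subsurfaces of a compact surface have bounded length. So, by Step 4, there is a finite set $\Lambda_0\subset\Lambda$ whose curves $\bar f^n\bar g^jc$ fill a subsurface $R$ that carries all the curves indexed by $\Lambda$.

By recurrence, $\Lambda_0+(m,j)\subset\Lambda$ for some $m>0$ and some $j$. Then $\kappa=\bar f^m\bar g^j$ maps $R$ into itself up to isotopy, and hence onto itself. Since $\bar K$ is infinite and $c$ is essential, $R$ has an essential boundary curve $b$. Replacing $\kappa$ by a power, we may assume $\kappa b=b$. By (2), $\kappa$ fixes every curve in $\bar Gb$.

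Join two curves of $\bar Gb$ when they cross, and let $\mathcal B$ be the connected component of $b$. By (1), $\mathcal B\neq\{b\}$. Exhaust $\mathcal B$ by finite connected families, which fill nonannular connected subsurfaces $R_1\subset R_2\subset\cdots$.

By (F1), $\kappa$ has finite order on each $R_i$. A power $\kappa^q$ that is trivial on $R_1$ is therefore trivial on every $R_i$. So every boundary curve of $R_i$ encloses a $\kappa^q$-invariant clopen subset of $\bar K$.

On $\bar K$, the element $\kappa^q$ acts as a nonzero power of $\bar f$, so there are only finitely many such subsets. Hence the planar surfaces $R_i$ have boundedly many boundary curves, and they stabilize to a subsurface $R_\infty$. The $\bar G$-translates of $R_\infty$ are equal or disjoint. An essential boundary curve of $R_\infty$ now contradicts (1). This proves Proposition 4.1. ∎

## 5. Invariant nodes

**Proposition 5.1.** *Under (H), the action of $G$ lifts to the universal cover of an invariant component of $P\setminus K$ in such a way that $f$ lifts to a node.*

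*Proof.* We induct on the number of minimal sets in $K$.

**Reduction to totally disconnected $K$.** Let $U$ be the unbounded component of $P\setminus K$. The components of $P\setminus U$ are nonseparating continua with connected boundaries contained in $K$.

Suppose $f$ preserves one of them, say $Q$. By Lemma 3.4, $f$ has a node rel $\partial Q$. It cannot lie over the annulus $P\setminus Q$, so it lies in an open disc $\Omega$ that is a component of $P\setminus\partial Q$. By (F5), $\Omega$ is $G$-invariant. If $\Omega\cap K=\emptyset$, we are done. Otherwise $\Omega\cap K$ is a union of fewer minimal sets, and we apply the induction hypothesis in the plane $\Omega$.

If $f$ preserves none of these continua, collapse each of them to a point. By Moore's theorem the quotient is a plane. The set $U$ is unchanged and (H) still holds. So we may assume that $K$ is totally disconnected and $U=P\setminus K$.

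**The model.** Choose a closed disc $D$ whose boundary misses $K$ and is $G$-invariant up to isotopy, with $K_1=K\cap D$ nonempty and as small as possible. Apply Proposition 4.1 to $K_1$, placing the discs of the system inside $D$. By the choice of $D$, the class $\bar f$ fixes no point of $\bar K_1$.

Let $\Sigma$ be the complement in $\operatorname{int}D$ of $K_1$ and these discs. Then $\Sigma\cong P\setminus\bar K_1$, and $\pi_1\Sigma$ is a nonabelian subgroup of $\pi_1U$. Let $f_1$ preserve $\Sigma$ and be isotopic to $f$ by an isotopy compactly supported in $U$.

We construct a homomorphism $G\to\mathrm{Aut}(\pi_1\Sigma)$ lifting the outer action, such that the corresponding lift of $f_1|_\Sigma$ is a node of nonzero index.

*Case 1: $\bar N$ is trivial.* Apply Lemma 3.4 to $f_1$ on the plane $\operatorname{int}D$, relative to the union of $K_1$ and the discs. Send $f$ to the automorphism defined by the resulting node, and send $N$ to the identity.

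*Case 2: $\bar K_1$ is finite.* Realize $\bar G$ by homeomorphisms as in (F2). This abelian group is virtually cyclic. If it has torsion, it fixes the unique fixed point in $P$ of a nontrivial periodic element. Otherwise it is cyclic, and it has a fixed point by Lemma 3.4. In both cases the fixed point $p$ is not in $\bar K_1$. Use the action on $\pi_1(\Sigma,p)$.

By (F2), the corresponding lift of the model of $\bar f$ is a node of nonzero index. Choose $f_1$ equal to this model on a large compact core of $\Sigma$. As in (E3), a fixed point of the lift over an end of $\Sigma$ would make $Z$ nontrivial. So the lift of $f_1$ has the same fixed set and index.

**Transfer to $U$.** Each automorphism of $\pi_1\Sigma$ in the outer class of $\gamma\in G$ extends to an automorphism of $\pi_1U$ in the outer class of $\gamma$. The extension is unique, because $\pi_1\Sigma$ has trivial centralizer. We therefore obtain a lift of the action to $\tilde U$.

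The lift $\hat f_1$ preserves a copy of $\tilde\Sigma$. It preserves no boundary line of $\tilde\Sigma$, since it would then commute with the stabilizer of that line. So it has no fixed point outside $\tilde\Sigma$, and it is a node of nonzero index.

Let $\hat f_t$ be the lifted isotopy from $\hat f$ to $\hat f_1$. Away from the support, its fixed points do not depend on $t$. Over the support, they project homeomorphically onto an open and closed subset of the compact fixed set of the isotopy there, because $Z(\hat f_t)=1$. So all the sets $\mathrm{Fix}(\hat f_t)$ lie in one compact set. By homotopy invariance of the index, $\hat f$ is a node. ∎

## 6. Proof of Theorem B

Call a group *good* if each of its actions on a plane with a nonempty compact invariant set has a fixed point. Cyclic groups are good by Lemma 3.4.

Let $G$ have nilpotency class at most $c$, and let $1=N_0\le\dots\le N_k=G$ be normal subgroups with cyclic quotients. We induct lexicographically on $(c,k)$. Write $N=N_{k-1}$ and $G=\langle N,f\rangle$. We may replace $G$ by $N\rtimes\mathbb Z$, which maps onto $G$ and embeds in $G\times\mathbb Z$.

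Choose a chain
$$\langle f\rangle=H_0\lhd H_1\lhd\dots\lhd H_l=\langle f,[G,G]\rangle\lhd H_{l+1}=G.$$
The groups $H_0,\dots,H_l$ are cyclic or of class less than $c$, so they are good.

**Claim 1.** *If $G$ acts on a plane and $\mathrm{Fix}(f)$ is compact and nonempty, then so is $\mathrm{Fix}(H_i)$ for each $i\le l$. In particular, $G$ has a nonempty compact invariant set.*

This follows by induction on $i$, since $\mathrm{Fix}(H_i)$ is $H_{i+1}$-invariant.

**Claim 2.** *If $G$ acts on a plane with a nonempty compact invariant set, then it has one inside $\mathrm{Fix}(N)$.*

Suppose $C\subset\mathrm{Fix}(N_i)$ is nonempty, compact and $G$-invariant, with $i+1<k$. We find such a set in $\mathrm{Fix}(N_{i+1})$. If $C$ meets $\mathrm{Fix}(N_{i+1})$, take the intersection.

Otherwise, let $X$ be the set of $x\in\mathrm{Fix}(N_{i+1})$ at which $N_{i+1}$ fixes no element of $\pi_1(P\setminus C,x)$ winding once around every point of $C$. This set is $G$-invariant, and it is bounded by (E3).

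To see that $X$ is nonempty, write $N_{i+1}=\langle N_i,e\rangle$. Apply Proposition 5.1 to the group $N_i\rtimes\mathbb Z$ and an $e$-minimal set $K\subset C$. This group is good by induction, and Claim 1 applies to it. So its lifted action has a fixed point. At the projection $x$ of that point, $e$ fixes no nontrivial element of $\pi_1(P\setminus K,x)$. Hence $x\in X$, and the closure of $X$ is the required set. This proves Claim 2.

**A minimal counterexample.** Call an action of $G$ on a plane *bad* if it has no fixed point and $A=\mathrm{Fix}(f)$ is compact and nonempty. If $G$ is not good, Claim 2 and Proposition 5.1 produce a bad action.

For a bad action, $B=\mathrm{Fix}(N)$ is disjoint from $A$. So the number $\nu$ of Nielsen classes of $f$ rel $B$ is finite. Choose a bad action minimizing $\nu$.

Let $\mathcal K$ be the family of nonempty finite unions of minimal sets in $B$. It is nonempty by Claims 1 and 2. For $K\in\mathcal K$, Proposition 5.1 gives a new bad action, in which $\mathrm{Fix}(\hat f)$ projects bijectively onto a Nielsen class $A_K$ rel $K$.

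The set $A_K$ is a union of classes rel $B$. Paths and homotopies in $P\setminus B$ lift to ones that miss $\mathrm{Fix}(\hat N)$. So the new value of $\nu$ is at most the number of classes rel $B$ contained in $A_K$. By minimality, $A_K=A$.

Let $L$ be the closure of $\bigcup\mathcal K$. By Lemma 3.5, $A$ is the class of a node $\hat f$ rel $L$. Write $\hat A=\mathrm{Fix}(\hat f)$.

**Lifting the group.** We extend $\langle\hat f\rangle$ successively to lifts $\hat H_i$ of $H_i$, such that $\mathrm{Fix}(\hat H_i)$ is the part of $\hat A$ lying over $\mathrm{Fix}(H_i)$.

Given $\hat H_i$ with $i\le l$, Claim 1 provides a point $\hat x\in\mathrm{Fix}(\hat H_i)$, lying over a point $x$. For $\gamma\in H_{i+1}$, the lift sending $\hat x$ to the point of $\hat A$ over $\gamma x$ normalizes $\hat H_i$. It is the only lift of $\gamma$ that does so, because $Z(\hat f)=1$. These lifts therefore form a lift $\hat H_{i+1}$ of $H_{i+1}$. It preserves $\mathrm{Fix}(\hat H_i)$, which projects injectively, so it has the required fixed set.

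We end with a bad action of $G$ on the universal cover of a component of $P\setminus L$. By Claims 1 and 2, it has a minimal set in $\mathrm{Fix}(\hat N)$. This projects to a minimal set in $B\setminus L$, contradicting the definition of $L$. ∎

## 7. Surfaces of negative Euler characteristic

We prove a statement about domains, which is better suited to induction than Theorem A.

**Theorem 7.1.** *Let $M$ be a domain whose fundamental group is finitely generated and nonabelian. Let a finitely generated nilpotent group $\Gamma$ act on $\tilde M$, commuting with the deck group. Suppose there are finitely many nonzero homomorphisms $\Gamma\to\mathbb Z$ such that $\tilde\gamma$ is tame whenever $\gamma$ lies outside all their kernels. Then $\Gamma$ fixes a point of $\tilde M$.*

We induct on the Hirsch length of $\Gamma$. By Theorem B it suffices to find a bounded orbit in $\tilde M$, so assume there is none. Then $\Gamma$ is infinite.

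Suppose $\Gamma$ is virtually cyclic. An element of infinite order is tame and has index at most $\chi(M)<0$, by Lemma 3.3 or, if $M$ is closed, by the Lefschetz theorem. It therefore has a fixed point, whose $\Gamma$-orbit is finite. So we may assume that $\Gamma/[\Gamma,\Gamma]$ has rank at least two.

### 7.1. Setup

Choose $n\ge3$ such that, among any $n$ homotopically nontrivial loops in $M$ that can be made disjoint in pairs, three are freely homotopic to powers of one simple closed curve. Let $J$ be an index set divided into $n+|\chi(M)|$ *blocks* of size $n$.

Choose surjections $\psi_i:\Gamma\to\mathbb Z$ for $i\in J$ that are not proportional to each other or to the given homomorphisms. Let $N_i=\ker\psi_i$, and let $B_i\subset M$ be the projection of $\mathrm{Fix}(\tilde N_i)$. This set is $\Gamma$-invariant, nonempty by induction, and compact by tameness. Since $\Gamma$ has no bounded orbit,
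$$\psi_i(\gamma)\ne0\quad\Longrightarrow\quad\tilde\gamma\text{ has no bounded orbit over }B_i.\tag{7.1}$$
In particular the $B_i$ are pairwise disjoint. Put $F_i=\bigcup_{j\ne i}B_j$.

**Lemma 7.2.** *Let $E\subset F_i$ be nonempty, compact and $\Gamma$-invariant. Let $\hat N_i$ be a lift of $N_i$ rel $E$ covering $\tilde N_i$. Then $Z(\hat N_i)$ is finitely generated and injects into $\pi_1M$. If it is nonabelian, then $\hat N_i$ has a fixed point.*

*Proof.* Let $f\in N_i$ lie outside the given kernels and outside every $N_j$ with $j\neq i$. By (7.1) and Lemma 3.1(b), $\hat f$ is tame. By Lemma 3.3, $Z(\hat f)$ is finitely generated.

Suppose a nontrivial element of $Z(\hat f)$ is trivial in $\pi_1M$. It gives a nontrivial $\tilde f$-invariant free homotopy class in $\tilde M\setminus\tilde E$. The outer boundary of the subsurface filled by this class encloses a nonempty compact $\tilde f$-invariant subset of $\tilde E$. This contradicts (7.1). So $Z(\hat f)$ injects into $\pi_1M$.

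It follows that a lift covering some $\tilde\gamma$ centralizes $Z(\hat f)$ as soon as it normalizes it. Going up a subnormal chain from $\langle f\rangle$ to $N_i$ gives $Z(\hat N_i)=Z(\hat f)$.

If this group is nonabelian, apply the induction hypothesis to $N_i$ and the domain $\tilde U/Z(\hat N_i)$, where $\tilde U$ is the cover on which $\hat N_i$ acts. ∎

For $x\in B_i$, let $H_x(E)$ be the subgroup of $\pi_1(M\setminus E,x)$ fixed by $N_i$, and put $H_x=H_x(F_i)$. The set $B_i$ splits into finitely many Nielsen classes of $N_i$ rel $F_i$, which $\Gamma$ permutes. Each element of the stabilizer of a class has a lift normalizing the corresponding $\hat N_i$. This has two consequences.

- If $H_x=1$, these lifts are unique and preserve the compact set $\mathrm{Fix}(\hat N_i)$. By Theorem B, the class of $x$ contains a point with finite $\Gamma$-orbit.
- If $H_x\ne1$, these lifts act on $H_x\le\pi_1M$ by conjugation by elements of its normalizer. A nontrivial finitely generated subgroup of a free group or a hyperbolic surface group has finite index in its normalizer. So the free homotopy class in $M\setminus F_i$ of each loop in $H_x$ has finite $\Gamma$-orbit.

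In the union of each $\Gamma$-orbit of classes choose a minimal set, finite if possible. Let $K_i\subset B_i$ be the union of these sets, and put $K_I=\bigcup_{i\in I}K_i$ for $I\subset J$. Then $K_i$ meets every class, and $H_x\ne1$ whenever $x\in K_i$ has infinite orbit.

Call a connected subsurface *large* if its fundamental group has nonabelian image in $\pi_1M$. There are at most $|\chi(M)|$ disjoint large subsurfaces, and no two of them are homotopic. So $\Gamma$ preserves each large piece of any invariant decomposition of $M$.

Let $E\subset\bigcup B_i$ be compact and invariant. Call a large compact subsurface of $M\setminus E$ *clean rel $E$* if it is $\pi_1$-injective in $M$ and $\Gamma$-invariant up to isotopy rel $E$. Its fundamental group is self-normalizing in $\pi_1M$, so each $\gamma\in\Gamma$ is isotopic rel $E$ to a map equal to the identity on it. We use the following observation several times.

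**(O)** Let $\Sigma$ be large, compact and $\pi_1$-injective in $M\setminus E$. Suppose $\gamma$ is isotopic rel $E$ to a map equal to the identity on $\Sigma$. Then $\tilde\gamma$ has bounded orbits over the points of $E$ in disc components of $M\setminus\Sigma$. If this holds for all $\gamma$ in a finite-index subgroup, then by (7.1) there are no such discs, and $\Sigma$ is $\pi_1$-injective in $M$.

### 7.2. Return loops

Take points $x_i\in K_i$ for $n$ distinct indices $i$, and small disjoint discs $O_i$ about them to which (E2) applies.

The group $\Gamma$ acts on the preimage of $B_i$ through $\psi_i$. Let $q>0$ lie in $\psi_i(N_j)$ for all $j\ne i$. The return times of $x_i$ to $O_i$ in $q\mathbb Z$ have bounded gaps. By (7.1), one of them carries $\tilde x_i$ into $T_i\tilde O_i$ for a deck transformation $T_i\ne1$. Fix such a return time for each $i$.

For a pair $i\ne j$, choose $g\in N_j$ realizing the return of $x_i$, and $f\in N_i$ realizing the return of $x_j$. Choose $u$ and $v$, supported in $O_i$ and $O_j$ respectively, such that $g'=ug$ and $f'=vf$ fix both $x_i$ and $x_j$.

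Since $\tilde g$ fixes $\tilde x_j$, the map $g'$ is isotopic to the identity rel $x_j$. By the Birman exact sequence, it is the push of $x_i$ along a loop
$$a_{ij}\in\pi_1(M\setminus\{x_j\},x_i),$$
whose image in $\pi_1M$ is $T_i^{\pm1}$. Similarly, $f'$ is the push of $x_j$ along a loop $a_{ji}$.

By (E2), $g'eg'^{-1}$ is isotopic to $geg^{-1}$ rel $F_i\cup\{x_i\}$ for all $e\in N_i$. So $g'$ preserves $H_{x_i}(E)$ for every compact invariant $E$ with $x_j\in E\subset F_i$. Hence $a_{ij}$ normalizes the image of this group in the free group $\pi_1(M\setminus\{x_j\},x_i)$. Therefore
$$H_{x_i}(E)\neq1\quad\Longrightarrow\quad\text{a nonzero power of }a_{ij}\text{ lies in the image of }H_{x_i}(E).\tag{7.2}$$

Say that $a_{ij}$ *encircles* $x_j$ if the subsurface it fills in $M\setminus\{x_j\}$ has a complementary disc in $M$.

For a loop of nonzero degree in $\mathbb C\setminus\{0\}$, say that a point is *inside* the loop if its winding number equals that of $0$, and *outside* if its winding number is zero.

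**Lemma 7.3.** *Suppose no $a_{ij}$ encircles $x_j$. Then there are three indices, say $1,2,3$, and an annular cover $\mathbb A\cong\mathbb C\setminus\{0\}$ of $M$ with the following properties.*

- *For $i,j\in\{1,2,3\}$, the loop $a_{ij}$ lifts to a loop $\hat a_{ij}$ based at a point $\hat x_i$.*
- *$\hat x_1$ is inside $\hat a_{21}$, and $\hat x_3$ is outside $\hat a_{23}$.*
- *$\hat x_2$ is outside $\hat a_{12}$ and inside $\hat a_{32}$.*

*Proof.* Fix a pair $i\neq j$ and work rel $\{x_i,x_j\}$. By (E2), $f'$ and $g'$ normalize the image $\Delta$ of $N_i\cap N_j$ in the mapping class group. Since $u$ and $v$ commute, (E2) also gives $vg'v^{-1}\simeq g'$. Hence
$$g'f'=g'vf\simeq vg'f\simeq v(gfg^{-1})g'=f'\,(f^{-1}gfg^{-1})\,g'.$$
The commutator on the right lies in $N_i\cap N_j$. So $\langle\Delta,f',g'\rangle$ is solvable, and by (F2) some nonzero powers of $f'$ and $g'$ commute.

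By (F2) and (F4), the supports of the two pushes are then pieces of the complement of a single multicurve in $M\setminus\{x_i,x_j\}$. They are different pieces, because $a_{ij}$ does not encircle $x_j$. So $a_{ij}$ and $a_{ji}$ have disjoint representatives.

By the choice of $n$, three of the $T_i$ are conjugate to powers of one simple loop. Let $\mathbb A$ be the corresponding cover. Of two disjoint loops of nonzero degree in $\mathbb A$, one lies inside the other, and the other lies outside the first. This defines a tournament on the three indices. Every tournament on three vertices has a vertex with both an incoming and an outgoing edge. Label that vertex $2$. ∎

### 7.3. No block has a clean subsurface

**Lemma 7.4.** *For each block $I$, there is no clean subsurface rel $K_I$.*

*Proof.* Suppose $\Sigma$ is one. For $i\in I$ put $E_i=K_{I\setminus\{i\}}$. The lifts rel $E_i$ that commute with $\pi_1\Sigma$ form a lift $\hat\Gamma$ covering $\tilde\Gamma$. By Lemma 7.2, $\hat N_i$ has a fixed point. Since $K_i$ meets every class, it has one over a point $x_i\in K_i$.

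The group $\hat\Gamma$ normalizes $Z(\hat N_i)=H_{x_i}(E_i)$. That group injects into $\pi_1M$, so $\hat\Gamma$ centralizes it. Let $R_i\subset M\setminus E_i$ be the subsurface it fills, placed so that $H_{x_i}(E_i)\le\pi_1(R_i,x_i)$. By (F1) and (O), $R_i$ is clean rel $E_i$.

Form the return loops of the points $x_i$, choosing $O_j$ disjoint from $R_i$ for $i\neq j$. By (7.2), a power of $a_{ij}$ is carried by $R_i$, so $a_{ij}$ does not encircle $x_j$. Apply Lemma 7.3.

Let $\hat R\subset\mathbb A$ be the component over $R_2$ that contains $\hat x_2$. It carries powers of $\hat a_{21}$ and $\hat a_{23}$. Since $R_2$ is large, $\hat R$ accumulates at an end of $\mathbb A$.

Each $\tilde\gamma$ is isotopic rel $\tilde E_2$ to a map equal to the identity on the preimage of $R_2$. So for $j=1,3$, the points $\tilde x_j$ and $T_j\tilde x_j$ lie in the same complementary component of that preimage. Thus $\hat x_j$ lies on a loop of nonzero degree disjoint from $\hat R$.

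If $\hat R$ accumulates at $\infty$, it follows that $\hat x_j$ is inside $\hat a_{2j}$ for both $j=1$ and $j=3$. If $\hat R$ accumulates at $0$, both are outside. Either case contradicts Lemma 7.3. ∎

### 7.4. End of the proof of Theorem 7.1

Let $X$ be the union of the finite orbits in $K_J$, and apply (F2) to the action on $(M,X)$. This gives a decomposition into pieces and a finite-index subgroup $\Gamma_0$. The *hull* of a large piece is obtained by filling in its marked points and complementary discs. There are at most $|\chi(M)|$ hulls, and their complement consists of annuli.

If a hull contains a point of $X\cap B_i$, then (O) and (7.1) show that $\psi_i|_{\Gamma_0}$ factors through the cyclic group by which $\Gamma_0$ acts on that piece. This can happen for at most one $i$ per hull. So there are at least $n$ blocks $I$ for which $X_I=X\cap K_I$ misses all hulls. For such a block, $\Gamma_0$ fixes the free homotopy class in $M\setminus X_I$ of every loop in a hull.

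Fix such a block $I$. Let $R_I\subset M\setminus K_I$ be the subsurface filled by the groups $H_x$ for $x\in B_j$, $j\notin I$. Up to conjugacy there are finitely many of these groups. By §7.1 and (F1), $R_I$ is $\Gamma$-invariant up to isotopy, and a finite-index subgroup acts trivially on it.

By (O) and Lemma 7.4, no component of $R_I$ is large. So $M\setminus R_I$ has a large component $\Sigma_I$. It is $\pi_1$-injective in $M$, because each component of $R_I$ carries a loop that is nontrivial in $M$.

We claim that $\Sigma_I\cap K_I$ is infinite. If it is finite, apply (F2) to $(\Sigma_I,\Sigma_I\cap K_I)$ and take a large piece.

- If a finite-index subgroup acts trivially on this piece, then by (O) its compact core is clean rel $K_I$. This contradicts Lemma 7.4.
- Otherwise some element is pseudo-Anosov on the piece. Some loop in a hull cannot be homotoped off the piece, so its class in $M\setminus X_I$ has infinite orbit. This contradicts the choice of $I$.

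So each of our $n$ blocks $I$ contains an index $i$ and a point $x_i\in K_i\cap\Sigma_I$ with infinite orbit. In particular $H_{x_i}\ne1$. Form the return loops of these $n$ points.

Let $i\in I$ and $j\ne i$ be two of the chosen indices. By (7.2), a power of $a_{ji}$ is freely homotopic in $M\setminus\{x_i\}$ into $R_I$. It is therefore homotopic off the large subsurface $\Sigma_I$, which contains $x_i$. So no encircling occurs, and Lemma 7.3 applies.

Let $I$ be the block of the middle point $x_2$. The component over $\Sigma_I$ in $\mathbb A$ that contains $\hat x_2$ accumulates at an end of $\mathbb A$. Powers of $\hat a_{12}$ and $\hat a_{32}$ can be homotoped off this component within $\mathbb A\setminus\{\hat x_2\}$. So $\hat x_2$ is inside both loops or outside both. This contradicts Lemma 7.3 and proves Theorem 7.1. ∎

## 8. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* The sets $\mathrm{Fix}_c(g)$ are compact, so we may assume that $G$ is finitely generated, and hence nilpotent. The lifts commuting with the deck group descend to the orientation cover, so we may assume that $S$ is oriented.

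If $\partial S\neq\emptyset$, double the surface and the action. Each half is $\pi_1$-injective in the double, so a common contractible fixed point in the double gives one in $S$.

We may therefore assume that $S$ is closed. Then $S$ is a domain on which every lift is tame, and Theorem 7.1 applies. ∎

*Proof of Corollary C.* We follow Brown's proof of the Cartwright–Littlewood theorem [B]. Let $Q$ be the continuum. By compactness, we may assume that $G$ is finitely generated.

Suppose $Q$ misses $\mathrm{Fix}(G)$, and let $U$ be the component of $\mathbb R^2\setminus\mathrm{Fix}(G)$ containing $Q$. Then $Q$ has a disc neighbourhood in $U$, so it lifts homeomorphically to a set $\tilde Q\subset\tilde U$. The lifts preserving $\tilde Q$ define an action of $G$ on the plane $\tilde U$ with a compact invariant set and no fixed point. This contradicts Theorem B.

For the closed disc, extend the action radially to the plane. ∎
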